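# The thermodynamic limit of matter coupled to the quantized electromagnetic field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the free energy per volume of neutral matter in non-relativistic QED, with the Planck background subtracted, has a shape-independent thermodynamic limit. This holds at every temperature $T\ge0$ and for all values of the fine structure constant, the nuclear charge and the ultraviolet cutoff. There is no infrared cutoff. Lieb and Loss formulated the problem in 2004 and proved a lower bound. The main tool is a thermal version of the photon localization that they introduced to prove the existence of atoms.

## 1. Introduction

### The model

Fix $\alpha>0$, $M>0$ and an integer $Z\ge1$. A bounded open set $\Omega\subset\mathbb R^3$, with Dirichlet boundary conditions, contains $N$ electrons (spin-$\frac12$ fermions of charge $z=-1$) and $K$ spinless nuclei (bosons or fermions of charge $z=Z$).

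The photons live on a torus $\mathbb T_U$ of side $U$. We regard functions on a torus as periodic functions on $\mathbb R^3$. With three-component annihilation operators $a(k)$, $k\in(2\pi/U)\mathbb Z^3\setminus\{0\}$, put
$$H_f=\sum_k|k|\,a^*(k)\cdot a(k),\qquad q(x)=U^{-3/2}\sum_k\frac{a(k)e^{ikx}+a^*(k)e^{-ikx}}{\sqrt{2|k|}},\qquad A=\varphi(p)P_\perp q. \tag{1}$$
Here $p=-i\nabla$, and $P_\perp$ projects onto divergence-free fields. The form factor $\varphi$ is $\sqrt{4\pi\alpha}$ times the ultraviolet cutoff function. We assume that $\varphi\ge0$ is radial and vanishes for $|k|>\Lambda$, and that it is

- either smooth,
- or non-increasing in $|k|$ and constant near $0$. This includes the sharp cutoff.

The Hamiltonian is $H=\tau(A)+\alpha V+H_f$, where
$$\tau(A)=\sum_{\rm electrons}\big(\sigma_i\cdot(p_i+A(x_i))\big)^2+\frac1M\sum_{\rm nuclei}\big(p_i-ZA(x_i)\big)^2,\qquad V=\sum_{i<j}\frac{z_iz_j}{|x_i-x_j|}. \tag{2}$$
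For $N=ZK$ define
$$F(K,\Omega,U,T)=-T\log\frac{\operatorname{Tr}e^{-H/T}}{\operatorname{Tr}e^{-H_f/T}},\qquad F(K,\Omega,U,0)=\inf\operatorname{spec}H. \tag{3}$$
This is the model of Lieb and Loss [2]. The problem is to prove that $\lim_{|\Omega|\to\infty}\lim_{U\to\infty}F/|\Omega|$ exists.

### Previous results

Without a dynamical field, the thermodynamic limit was established by Lieb and Lebowitz [3], and in greater generality by Hainzl, Lewin and Solovej [4]. For static dipolar forces it is due to Griffiths and to Banerjee, Griffiths and Widom [5].

With the quantized field, the best results I know are lower bounds. Bugliaro, Fefferman, Fröhlich and Graf [6] proved stability at $T=0$, for all $\alpha$ and $Z$ in the second of their papers. Lieb and Loss [2] bounded $F/|\Omega|$ from below at $T>0$, for $\alpha<1/98$ and small $Z\alpha^2$. They left the existence of both limits open. I know of no later proof of the thermodynamic limit, even at $T=0$ or for small nonzero coupling.

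### The result

Call a sequence of bounded open sets *regular* if $|\Omega_j|\to\infty$ and
$$\big|\{x:\operatorname{dist}(x,\partial\Omega_j)\le t_j|\Omega_j|^{1/3}\}\big|=o(|\Omega_j|)\quad\text{whenever }t_j\to0 .$$
This is a Fisher-type condition. It holds for the dilates of any bounded open set whose boundary has measure zero.

**Theorem.** *Let $\alpha,M,Z,\varphi$ be as above and let $T\ge0$.*

1. *For all $K$ and $\Omega$, the limit $F(K,\Omega,\infty,T)=\lim_{U\to\infty}F(K,\Omega,U,T)$ exists.*
2. *There is a finite function $f(\rho,T)$, convex in $\rho>0$, such that*
$$\lim_{j\to\infty}\frac{F(K_j,\Omega_j,U_j,T)}{|\Omega_j|}=f(\rho,T)$$
*for every regular sequence $\Omega_j$, all $K_j$ with $K_j/|\Omega_j|\to\rho$, and all $U_j\in[2\operatorname{diam}\Omega_j,\infty]$.*

In particular, the limit is the same whether the field fills all of space or a box comparable to the container.

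### The method

The key idea of Lieb and Loss in [1] is to localize photons in position space by a smooth cutoff on a scale $\ell$, with an error of smaller order than $1/\ell$. Separately constructed systems can then share one photon field.

We turn this cutoff into a quantum channel that maps the Planck state exactly to the Planck state. The background then cancels, and monotonicity of relative entropy controls the entropy. The error in the vector potential is of relative order $\ell^{-2}$, which is small enough for $\ell^3$ particles.

Very soft photons can carry a macroscopic magnetic field, so we treat them separately. We measure their field and close its flux lines by reflection. This plays the role of Griffiths' domain reversal [5]. For the Coulomb force we use the sliding method of [7], with conducting cubes, and then replace the conductors by a few real particles.

We use the following published results.

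- **Baxter's inequality** [8]: $V\ge-(2Z+1)\sum_{\rm electrons}d(x_i)^{-1}$, where $d$ is the distance to the nearest nucleus.
- **The Lieb–Solovej–Yngvason inequality** [9]: if $\mathcal P_a=(\sigma\cdot(p+a))^2$ and $b=\operatorname{curl}a$ is constant, then $\operatorname{Tr}(\mathcal P_a-w)_-\le C\int(w^{5/2}+|b|w^{3/2})$ for $w\ge0$.
- **Strong subadditivity** of entropy and **monotonicity** of relative entropy under channels [10].

## 2. Preliminaries

Constants $C$ depend only on $\alpha,M,Z$ and on upper bounds for $\Lambda$, $\sup\varphi$, $T$ and the density. Constants $C_*$ may also depend on $\varphi$, $T$ and two small parameters $\kappa,\delta$ introduced in Section 3. All estimates are uniform in $U\ge1$.

### 2.1 Fields and entropy

Uncoupled oscillators cancel in (3), so each field may be taken to have finitely many modes. Its one-particle space $\mathfrak h$ consists of trigonometric polynomials, and we write $\omega=|p|$. In the Schrödinger representation $q$ is a real element of $\mathfrak h$, and $H_f=\frac12(-\Delta_q+\|\omega q\|^2)-\text{const}$. The operator $\tau(A)$ is diagonal in $q$.

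Let $\gamma$ be the Gibbs state of $H_f$ and $F_0$ its free energy. At $T=0$ these are the vacuum and $0$. In $\gamma$, the variable $q$ has covariance $\Theta(\omega^2)$, where
$$\Theta(\lambda)=\frac{\coth(\sqrt\lambda/2T)}{2\sqrt\lambda}=T\sum_{n\in\mathbb Z}\frac1{\lambda+(2\pi nT)^2}\le\frac T\lambda+\frac1{2\sqrt\lambda}. \tag{4}$$
At $T=0$ the sum becomes an integral. There are at most $Cr^3U^3$ nonzero wave vectors with $|k|\le r$. Hence $A(x)$ and its derivatives have bounded variances in $\gamma$.

If $\varphi^2=\varphi_1^2+\varphi_2^2$, we may replace $A$ by the sum of two independent fields with form factors $\varphi_1,\varphi_2$, without changing $F$. Indeed, a rotation of each pair of oscillators decouples one of them. Putting the second field in its Gibbs state gives
$$F_\varphi\le F_{\varphi_1}+C(N+K)\,U^{-3}\sum_k\varphi_2(k)^2|k|^{-2}. \tag{5}$$

A *state* $\Gamma$ is a density matrix with bounded total particle number $\mathcal N$ and finite expectation of $\sum p_i^2+H_f$. All entropies below are therefore finite. Write $\Gamma_m,\Gamma_f$ for the matter and field marginals, and put
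$$\mathcal T=\langle\tau\rangle,\qquad \mathcal S=\langle H_f\rangle-TS(\Gamma)-F_0,\qquad \mathcal R=\langle H_f\rangle-TS(\Gamma_f)-F_0\ge0. \tag{6}$$
We allow a smooth classical potential to be added to $A$ in $\tau$. The variational principle reads
$$F=\inf_\Gamma\big(\mathcal T+\alpha\langle V\rangle+\mathcal S\big). \tag{7}$$

We need two standard facts about measurements. First, let $\sum_aw_a^*w_a=1$, with $m$ outcomes, and write $w_a\Gamma w_a^*=p_a\Gamma_a$ with $\Gamma_a$ normalized. Since pinching does not decrease entropy,
$$S(\Gamma)\le\sum_ap_aS(\Gamma_a)+\log m. \tag{8}$$
Second, measure the variable $q$ of a field whose marginal is $\Gamma_1$, and let $\Gamma^q$ be the conditional state of everything else. Monotonicity of mutual information gives
$$S(\Gamma)\le S(\Gamma_1)+\mathbb E\,S(\Gamma^q). \tag{9}$$

### 2.2 Field bounds

**Lemma 1.** *Let $\mathcal W$ be a quadratic form with $0\le\mathcal W(q)\le\frac\theta2\|\omega q\|^2$, where $\theta<1$. Then $\langle\mathcal W\rangle\le\mathcal R+(1-\theta)^{-1}\langle\mathcal W\rangle_\gamma$.*

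*Proof.* Write $\mathcal W=\frac12\langle q,wq\rangle$, and let $F_s$ be the free energy of $H_f-s\mathcal W$ for $0\le s\le1$. By (4), $\Theta$ is operator decreasing and $\Theta((1-\theta)\lambda)\le(1-\theta)^{-1}\Theta(\lambda)$. Hence
$$-\partial_sF_s=\tfrac12\operatorname{Tr}w\,\Theta(\omega^2-sw)\le(1-\theta)^{-1}\langle\mathcal W\rangle_\gamma .$$
The variational principle gives $\mathcal R-\langle\mathcal W\rangle\ge F_1-F_0$. ∎

Rescaling $\mathcal W$ and taking $\theta=\frac12$, we get
$$0\le\mathcal W\le\lambda\|\omega q\|^2\quad\Longrightarrow\quad\langle\mathcal W\rangle\le4\lambda\mathcal R+2\langle\mathcal W\rangle_\gamma. \tag{10}$$

For a container $\Omega$ and a smooth magnetic field $b$, define
$$\mathcal Z=\{z\in\mathbb Z^3:\operatorname{dist}(z,\Omega)<1\},\qquad m_z=1+\sup_{B(z,3)}(|b|+|\nabla b|),\qquad\mathcal M=\sum_{z\in\mathcal Z}m_z^2 .$$
Take $b=\operatorname{curl}A$ and suppose $\operatorname{diam}\Omega\le2U$. Sobolev's inequality gives $\mathcal M\le C|\mathcal Z|+C\sum_z\|b\|^2_{H^3(B(z,3))}$. Because of the ultraviolet cutoff, (10) applies to the last sum. Thus
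$$\langle\mathcal M\rangle\le C(\mathcal R+|\mathcal Z|). \tag{11}$$

### 2.3 Stability

For a kernel $R$, write $V_R=\sum_{i<j}z_iz_jR(x_i,x_j)$. Let $Y(x)=e^{-|x|}/|x|$.

**Lemma 2.** *Let $a$ be a smooth classical potential, $0<\lambda\le1$ and $s\ge1$. For arbitrary particle numbers in $\Omega$, both $-V$ and $-V_Y$ are bounded above by $\lambda(\tau(a)+\mathcal M)+C_\lambda\mathcal N$. Moreover, with the trace taken over all particle numbers,*
$$\log\operatorname{Tr}e^{-\lambda\tau(a)-s\mathcal N}\le C_\lambda e^{-s}\mathcal M .$$

*Proof.* We first show that the Dirichlet Pauli operator satisfies, for $w\ge0$,
$$\operatorname{Tr}(\mathcal P_a-w)_-\le C\mathcal M+C\sum_{z\in\mathcal Z}\int_{B(z,3)}(w^{5/2}+m_zw^{3/2}). \tag{12}$$
We approximate locally by constant fields, as in [11]. Use the IMS formula to localize to the balls $B(z,1)$. Localize each piece again to balls $B(y,r_z)$ of bounded overlap, with $r_z=m_z^{-1/3}$. The localization error is at most $Cm_z^{2/3}$.

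In the Poincaré gauge centred at $y$, the potential $a$ differs on $B(y,r_z)$ by at most $Cm_zr_z^2=Cm_z^{1/3}$ from a potential $a_y$ of the constant field $b(y)$. So $\mathcal P_a\ge\frac12\mathcal P_{a_y}-Cm_z^{2/3}$ there. Apply [9] to $(w+Cm_z^{2/3})1_{B(y,r_z)}$ and sum over the balls. This gives (12).

Baxter's bound also holds for $V_Y$. To see this, cut space by an isotropic Poisson process of planes, normalized so that $x,y$ lie in the same cell with probability $e^{-|x-y|}$. Then $V_Y$ is the mean of the sum of the Coulomb energies of the cells. Restricting to a cell can only increase $d$.

Fix the nuclei, and use $1/d\le1+w_0$ with $w_0=d^{-1}1_{d<1}$. If $B(z,4)$ contains $k_z$ nuclei, then
$$\int_{B(z,3)}w_0^{5/2}\le Ck_z,\qquad\int_{B(z,3)}w_0^{3/2}\le Ck_z^{1/2}.$$
For the second bound, split the integral at $d=k_z^{-1/3}$. By (12) and the Pauli principle, for any $\lambda'>0$,
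$$(2Z+1)\sum_{\rm electrons}w_0(x_i)\le\lambda'\tau(a)+C\lambda'\mathcal M+C_{\lambda'}\sum_z(k_z+m_zk_z^{1/2}).$$
Since $\sum k_z\le CK$, the first claim follows by the Schwarz inequality.

For the second claim, (12) with constant $w$ gives
$$\operatorname{Tr}e^{-\lambda\mathcal P_a}=\lambda^2\int_0^\infty e^{-\lambda E}\operatorname{Tr}(\mathcal P_a-E)_-\,dE\le C_\lambda\mathcal M .$$
The one-nucleus heat trace is at most $C_\lambda|\Omega|\le C_\lambda\mathcal M$ by the diamagnetic inequality. Now use the ideal gas formulas, with $\log(1+x)\le x$ and $-\log(1-x)\le2x$ for $0\le x\le1/e$. ∎

Applying (9) to the whole field, and then the variational principle for each $q$, gives
$$S(\Gamma)-S(\Gamma_f)\le\lambda\mathcal T+s\langle\mathcal N\rangle+C_\lambda e^{-s}\langle\mathcal M\rangle. \tag{13}$$
Consequently, for every $\epsilon>0$,
$$\max\{-\langle V\rangle,\,-\langle V_Y\rangle,\,\mathcal R-\mathcal S\}\le\epsilon(\mathcal T+\langle\mathcal M\rangle)+C_\epsilon\langle\mathcal N\rangle. \tag{14}$$

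### 2.4 Adding particles

Write $D(\mu,\nu)=\iint|x-y|^{-1}\mu(dx)\nu(dy)$.

**Lemma 3.** *Let $a$ be a smooth classical potential. Assign to each of finitely many particles a probability density $f_i$ on a compact set $\Sigma$, with $\sum f_i\le n_0$. Put $\mu'=\sum z_if_i$. There is a state of these particles, supported within distance $1$ of $\Sigma$, with the following properties.*

- *$\langle V\rangle\le\frac12D(\mu',\mu')$.*
- *At distance greater than $1$ from $\Sigma$, its mean Coulomb potential equals that of $\mu'$.*
- *In its product with any field state,*
$$\langle\tau(A+a)\rangle\le Cn_0\int_\Sigma\Big(1+n_0+\sup_{B(y,1)}\big(|\operatorname{curl}a|^2+\langle|A|^2\rangle\big)\Big)dy .$$

*Proof.* Choose independent points $y_i$ with laws $f_i$, and let $r_i=\min\{1,\frac12\min_{j\ne i}|y_i-y_j|\}$. For $r\le1$ we have $\mathbb P(r_i<r\mid y_i)\le Cn_0r^3$. Hence $\mathbb E(r_i^{-2}\mid y_i)\le C(1+n_0)$.

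Put particle $i$ in a fixed radial bump rescaled to $B(y_i,r_i)$. Multiply it by the phase that transforms $a$ to the Poincaré gauge centred at $y_i$. The balls are disjoint, so symmetrizing or antisymmetrizing does not change the energy. Average the resulting state over the $y_i$.

The kinetic bound is immediate. Newton's theorem gives the statement about the potential, and also $\langle V\rangle=\sum_{i<j}z_iz_jD(f_i,f_j)\le\frac12D(\mu',\mu')$. ∎

Consider a sequence as in the Theorem, with finite $U_j$ and large $j$. Take all $f_i$ uniform on $\{x:\operatorname{dist}(x,\Omega^c)\ge2\}$, and put the field in $\gamma$. This gives $F\le C|\Omega|$. By (11) and (14), every state within $1$ of the infimum (7) therefore satisfies
$$|F|+\mathcal T+\mathcal R+\langle\mathcal M\rangle\le C|\Omega|,\qquad\langle V\rangle\le C|\Omega|,\qquad\langle V_Y\rangle\ge-C|\Omega|. \tag{15}$$
These bounds also hold when the field is split into two independent fields.

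## 3. Localization of thermal photons

In Sections 3–6, $\varphi$ is smooth. Fix small $\kappa,\delta>0$. Choose smooth radial $\chi_h,\chi_s\ge0$ with $\chi_h^2+\chi_s^2=1$, such that $\chi_h=0$ for $|k|\le\kappa$ and $\chi_s=0$ for $|k|\ge2\kappa$. Split the field into two independent fields:

- a *hard* field, with form factor $\varphi_h=\varphi\chi_h$ and modes $\kappa\le|k|\le\Lambda$;
- a *soft* field, with form factor $\varphi_s=\varphi\chi_s$ and modes $0<|k|\le2\kappa$.

Let $\ell$ be large, depending on $\kappa,\delta$. For a cube $Q$ of side $\ell$, put
$$Q^r=\{x\in Q:\operatorname{dist}(x,\partial Q)>r\delta\ell\}.$$
Cutoff functions on $Q$ are rescalings of fixed functions on the unit cube. We write $O(\ell^{-\infty})$ for a quantity that is $O(\ell^{-n})$ for every $n$, at fixed $\kappa,\delta$.

The next lemma uses the standard construction of Gaussian channels; see [12]. Write $\Phi(g)=a(g)+a^*(g)$ and $n=(e^{\omega/T}-1)^{-1}$.

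**Lemma 4.** *Let $J:\mathfrak h\to\mathfrak h'$ be a linear map between the one-particle spaces of two fields. If $T>0$, assume $JnJ^*\le n'$ and $J(n+1)J^*\le n'+1$. If $T=0$, assume $\|J\|\le1$ and $J^*\omega'J\le\omega$.*

*Then there is a channel from the first field to the second that maps $\gamma$ to $\gamma'$ and does not increase $\mathcal S$. It realizes $\Phi'(g)$ as $\Phi(J^*g)$ plus a centred noise that is independent of the input.*

*Proof.* Set $X_1=(n'+1-J(n+1)J^*)^{1/2}$ and $X_2=(n'-JnJ^*)^{1/2}$, with $n=n'=0$ at $T=0$. Adjoin two fields $a_1,a_2$ in their vacua, and define
$$a'(g)=a(J^*g)+a_1(X_1g)+a_2^*(\overline{X_2g}).$$
These operators satisfy the canonical commutation relations, because $JJ^*+X_1^2-X_2^2=1$. By the Stone–von Neumann theorem they act on a tensor factor. Tracing out the other factor defines the channel.

The image of $\gamma$ is centred and Gaussian, with $\langle a'a'\rangle=0$ and occupation operator $JnJ^*+X_2^2=n'$. So it is $\gamma'$.

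For $T>0$ we have $\mathcal S=TS(\Gamma\,\|\,\Gamma_m\otimes\gamma)-TS(\Gamma_m)$, and monotonicity applies. For $T=0$ the new field energy is $\langle d\Gamma(J^*\omega'J)\rangle\le\langle H_f\rangle$. ∎

Let $\{Q_c\}_{c\in\mathcal C}$ be cubes from a grid of side $\ell$, whose union has diameter less than $U$. The *global system* has one hard field on $\mathbb T_U$. The *local system* has an independent hard field on each $Q_c$, regarded as a torus, which acts on the particles in $Q_c$. The same classical potential may be added in both systems.

**Proposition 5.** *Let $\Gamma$ be a state of either system, with all particles in $\bigcup_cQ_c^3$ and at most $\bar n$ particles in each cube. There is a state $\Gamma'$ of the other system, with the same matter marginal, such that $\mathcal S(\Gamma')\le\mathcal S(\Gamma)$ and*
$$\mathcal T(\Gamma')^{1/2}\le\mathcal T(\Gamma)^{1/2}+C_*\bar n^{1/2}\ell^{-2}\big(\mathcal R(\Gamma)+\ell^3|\mathcal C|\big)^{1/2}. \tag{16}$$
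*In particular, if $\bar n\le\ell^{3.1}$, then*
$$\mathcal T(\Gamma')\le\mathcal T(\Gamma)+C_*\ell^{-0.45}\big(\mathcal T(\Gamma)+\mathcal R(\Gamma)+\ell^3|\mathcal C|\big). \tag{17}$$

*Proof.* **The channel.** Choose $j_c\in C_c^\infty(Q_c^1)$ with $0\le j_c\le1$ and $j_c=1$ on $Q_c^2$, such that $j_0=(1-\sum j_c^2)^{1/2}$ is smooth. Define
$$I:L^2(\mathbb T_U;\mathbb C^3)\to\bigoplus_cL^2(Q_c;\mathbb C^3),\qquad I\psi=(j_c\psi)_c .$$

Let $m>0$ be a smooth even function on $\mathbb R^3$ that is constant outside a compact set. On each torus, $m=m(p)$ is a constant plus convolution with the same Schwartz function $\check m$.

The operators $j_cmj_c$ on $\mathbb T_U$ and on $Q_c$ differ only through periodic images at distance at least $2\delta\ell$. Their difference therefore has norm $O(\ell^{-\infty})$. The same holds for the sum over $c$, since the supports are disjoint.

On $\mathbb T_U$, the operator $\sum_{c\in\mathcal C\cup\{0\}}j_cmj_c-m$ acts on periodic functions by the kernel
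$$-\tfrac12\check m(x-y)\sum_{c\in\mathcal C\cup\{0\}}(j_c(x)-j_c(y))^2 .$$
This is bounded by $C_*\ell^{-2}|x-y|^2|\check m(x-y)|$. Since $j_0mj_0\ge0$ and $\inf m>0$, we obtain the first of the inequalities
$$I^*mI\le(1+C_*\ell^{-2})m,\qquad ImI^*\le(1+C_*\ell^{-2})m. \tag{18}$$
The second is equivalent to the first for $1/m$, since both bound $\|m^{-1/2}Im^{1/2}\|^2$.

Apply (18) to functions $m$ that agree on $\kappa\le|k|\le\Lambda$ with $n$ and $n+1$, or with $1$ and $|k|$ if $T=0$. Let $J_0$ be the compression of $I$ to the hard modes. For a suitable $C_*$, both $(1-C_*\ell^{-2})J_0$ and its adjoint satisfy the hypotheses of Lemma 4. Let $J$ be the one that goes in the required direction, and let $\Gamma'$ be the output of the channel.

**The kinetic energy.** The hard vector potential is $g*(2\omega)^{1/2}q$, where $g$ is the real Schwartz kernel with symbol $\varphi_h(k)(2|k|)^{-1/2}P_\perp(k)$. For $x\in Q_c^3$ define
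$$(E\psi)(x)=(g*J\psi)(x)-(g*\psi)(x).$$
Here, for an element of the local space, we use its $c$-th component extended periodically.

The projections onto hard modes may be omitted next to $g$. Apart from those projections and the factor $1-C_*\ell^{-2}$, the two periodic functions being convolved agree on $B(x,\delta\ell)$. By the decay of $g$ and Young's inequality,
$$\sum_c\|E\psi\|^2_{H^2(Q_c^3)}\le C_*\ell^{-4}\|\psi\|^2,\qquad|\partial^\beta E\psi(x)|\le C_*\ell^{-2}\|\psi\|\quad(|\beta|\le2).$$

The output potential is $A'=A+\tilde A+\text{noise}$, where $\tilde A=E(2\omega)^{1/2}q$. Since $\omega\ge\kappa$, the first bound above verifies the hypothesis of (10). The second controls the expectation in $\gamma$. With Sobolev's inequality we get
$$\sum_c\Big\langle\sup_{Q_c^3}|\tilde A|^2\Big\rangle\le C_*\ell^{-4}(\mathcal R+\ell^3|\mathcal C|).$$

The noise has variance $\langle|A'(x)|^2\rangle_{\gamma'}-\langle|A(x)+\tilde A(x)|^2\rangle_\gamma$. This is at most $C_*\ell^{-2}$, because the thermal variances on the two tori differ by $O(\ell^{-\infty})$, by Poisson summation. The triangle inequality for $\mathcal T^{1/2}$ now gives (16), and (17) follows. ∎

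## 4. Cells and screening

### 4.1 Conducting cubes

Let $O=Q^5$, and let $G(x,y)=|x-y|^{-1}-h(x,y)$ be its Dirichlet Green function. We also write $G(\cdot,\cdot)$ for the associated quadratic form.

Choose $\theta\in C_c^\infty(Q^7)$ with $0\le\theta\le1$, $\theta=1$ on $Q^8$ and $|\nabla\theta|\le C/(\delta\ell)$, such that $(1-\theta^2)^{1/2}$ is smooth. Put $u=\theta^2$ and
$$W(x-y)=\ell^{-3}\int_{\mathbb R^3}u(x-v)G(x-v,y-v)u(y-v)\,dv .$$
Let $\eta$ be a fixed smooth radial probability density, rescaled to have support in $B(0,\delta\ell)$.

**Lemma 6.** *There is a universal $C_0$ such that the following hold for small $\delta$ and large $\ell$, with $\varepsilon=C_0\sqrt\delta$.*

*(a) For some $\varepsilon'\in[\varepsilon,2\varepsilon]$, we have $V\ge(1-\varepsilon)V_W+\varepsilon'V_Y-C\varepsilon\mathcal N$.*

*(b) For particles in $Q^7$, we have $V_G\ge V_Y+\frac12G(\varrho,\varrho)-C\mathcal N$, where $\varrho=\sum_iz_i\eta(\cdot-x_i)$.*

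*Proof.* We use that $V_R\ge-CR(0)\mathcal N$ for a bounded continuous $R$ with $\hat R\ge0$.

(a) Let $e_k=e^{ikx}$, and let $\|\cdot\|_{-1}$ be the norm dual to $\|\nabla\cdot\|_2$ on $H_0^1(O)$. Then $\hat W(k)=4\pi\ell^{-3}\|ue_k\|_{-1}^2$. For $\psi\in H^1_0(O)$, integration by parts gives
$$\Big|\int ue_k\psi\Big|\le|k|^{-1}\Big(\ell^{3/2}\|\nabla\psi\|_2+\int|\nabla u||\psi|\Big)\le|k|^{-1}\ell^{3/2}(1+C\sqrt\delta)\|\nabla\psi\|_2 .$$
The last step is Hardy's inequality in $O$. Indeed, $\operatorname{dist}(\cdot,\partial O)|\nabla u|$ is bounded by $C$ and is supported on a set of volume at most $C\delta\ell^3$. For a suitable $C_0$ it follows that
$$(1-\varepsilon)\hat W(k)\le4\pi(1-\varepsilon/2)|k|^{-2}. \tag{19}$$

Next, $|k|^2ue_k=-\Delta(ue_k)+r$, where $r=2\operatorname{div}(e_k\nabla u)-e_k\Delta u$. Poincaré's inequality gives $\|r\|_{-1}^2\le C_*\ell$. Expanding the square,
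$$|k|^4\|ue_k\|_{-1}^2=|k|^2\|u\|_2^2-\|\nabla u\|_2^2+\|r\|_{-1}^2 .$$
With $\bar u=\ell^{-3}\|u\|_2^2\in[1-48\delta,1]$, this gives
$$\hat W(k)\le4\pi\big(\bar u|k|^{-2}+C_*\ell^{-2}|k|^{-4}\big). \tag{20}$$

Put $\varepsilon'=1-(1-\varepsilon)\bar u$ and $R=|x|^{-1}-(1-\varepsilon)W-\varepsilon'Y$. For $|k|\le\frac12$, (19) gives $\hat R/4\pi\ge2\varepsilon-\varepsilon'\ge0$. For $|k|\ge\frac12$, (20) gives $\hat R/4\pi\ge(\varepsilon'/5-C_*\ell^{-2})|k|^{-4}\ge0$.

The autocorrelation of $u$ is smooth and even, and $0\le h\le(2\delta\ell)^{-1}$ on $Q^7\times Q^7$. So $R$ is continuous, with $R(0)\le\varepsilon'+C_*/\ell\le3\varepsilon$. This proves (a).

(b) Put $\eta_i=\eta(\cdot-x_i)$. Since $h$ is harmonic in each variable,
$$G(x_i,x_j)=G(\eta_i,\eta_j)+Y(x_i-x_j)+R_1(x_i-x_j),\qquad R_1=\frac{1-e^{-|x|}}{|x|}-\eta*\eta*\frac1{|x|}.$$
For large $\ell$ we have $\hat\eta(k)^2\le(1+|k|^2)^{-1}$, and so $\hat R_1\ge0$. Also $R_1(0)\le1$ and $G(\eta_i,\eta_i)\le1$. Sum over pairs. ∎

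### 4.2 Cells

Let $b$ be a smooth divergence-free field on $\overline Q$. Extend it to a field $\tilde b$ on $\mathbb R^3$ by reflections in the faces of the grid, taking the normal component even and the tangential components odd. Then $\tilde b$ is $2\ell$-periodic and divergence-free as a distribution. It has mean zero, because each component is odd under some reflection.

Let $a_b$ be the potential of the smooth field $\varphi_s(p)\tilde b$, in the Poincaré gauge at the centre of $Q$. Write $\|b\|=\|b\|_{L^2(Q)}$.

The potential $a_b$ depends very little on the choice of extension. Let $b'$ be another periodic, locally square-integrable, divergence-free field that equals $b$ on $Q$, and let $\operatorname{curl}a=\varphi_s(p)b'$. Since $\varphi_s(p)$ has a Schwartz kernel, the Poincaré gauge for $a$ satisfies
$$\sup_{Q^3}|a-a_b|\le O(\ell^{-\infty})\sum_{z\in\mathbb Z^3}(1+|z|)^{-4}\|b'\|_{L^2(Q+\ell z)}. \tag{21}$$

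A **cell** is a pair $\xi=(b,\Gamma)$, where $\Gamma$ is a joint state of particles in $Q^3$ and of the hard field on the torus $Q$. The numbers of electrons and nuclei are definite, and their total is at most $\ell^{3.1}$. The particles see the hard field plus $a_b$. Let $K(\xi)$ be the number of nuclei, and define
$$\mathcal F(\xi)=\mathcal T+\alpha\langle V\rangle+\mathcal S+\tfrac12\|b\|^2,\qquad\mathcal E(\xi)=\mathcal T+\mathcal R+\tfrac12\|b\|^2 .$$

- A cell is **sealed** if $\mathcal E\le\ell^{3.3}$ and its mean Coulomb potential vanishes outside $Q^3$. A sealed cell is neutral.
- A cell is **inner** if it has at most $\frac12\ell^{3.1}$ particles, all in $Q^7$. For an inner cell, $\mathcal F_G$ denotes $\mathcal F$ with $V$ replaced by $V_G$.

The *empty cell* has no particles, $b=0$ and field state $\gamma$. It is inner and sealed, with $\mathcal F=\mathcal F_G=0$.

**Proposition 7.** *Let $\xi$ be a random inner cell with $\mathbb E\mathcal F_G(\xi)\le C_*\ell^3$ and $\mathbb E\mathcal N\le C_*\ell^3$. There is a random sealed cell $\xi'$ such that, as $\ell\to\infty$,*
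$$\mathbb E\mathcal F(\xi')\le\mathbb E\mathcal F_G(\xi)+o(\ell^3),\qquad\mathbb EK(\xi')=\mathbb EK(\xi)+o(\ell^3).$$

*Proof.* Let $\nu_x$ be harmonic measure on $\partial O$ seen from $x\in O$. Its potential is $h(x,\cdot)$ in $O$ and $|x-\cdot|^{-1}$ on the complement of $O$. Hence $D(\nu_x,\nu_y)=h(x,y)$.

Work in the real Hilbert space with norm $\|\nu\|_D=D(\nu,\nu)^{1/2}$, and put $X=\sum_iz_i\nu_{x_i}$. Then
$$V\le V_G+\tfrac12\|X\|_D^2. \tag{22}$$
The mean value property $\nu_x=\int\eta(x-y)\nu_y\,dy$ gives $\|\partial^\beta\nu_x\|_D\le C_*\ell^{-1/2-|\beta|}$ on $Q^7$, for $|\beta|\le8$.

**Step 1: make $X$ almost deterministic.** Divide $Q^7$ into $O(\ell)$ cubes of side at most $\ell^{2/3}$. In each of them, expand $\nu_x$ to seventh order. The remainder is $O(\ell^{-1/2-8/3})$, and there are at most $\ell^{3.1}$ particles. Thus $X$ always lies within distance $C_*$ of a fixed subspace of dimension $d\le C_*\ell$.

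Let $X_1,\dots,X_d$ be the coordinates of $X$ along an orthonormal basis of this subspace. Choose a real $\chi\in C_c^\infty(-1,1)$ with $\sum_{a\in\mathbb Z}\chi(\cdot-a)^2=1$. Perform the measurement
$$w_a=\prod_{s=1}^d\chi(X_s-a_s),\qquad a\in\mathbb Z^d.$$
The functions $w_a$ are symmetric in the particles of each species.

By the IMS formula, the mean kinetic energy rises by at most $C\sup\sum_i\|\nabla\nu_{x_i}\|_D^2\le C_*\ell^{0.1}$. There are at most $(C_*\ell^3)^d$ outcomes, so by (8) the mean of $\mathcal S$ rises by at most $C_*\ell\log\ell$. The other terms of $\mathcal F_G$ keep their means. We may therefore assume that every realization of $\xi$ satisfies
$$\big\langle\|X-\langle X\rangle\|_D^2\big\rangle\le C_*\ell. \tag{23}$$

**Step 2: discard cells of high energy.** Let $\mu$ be the mean charge density of the cell, and put $\mathcal E'=\mathcal E+\alpha G(\eta*\mu,\eta*\mu)$. By (11), and by Sobolev's inequality for the band-limited field $\varphi_s(p)\tilde b$, we have $\langle\mathcal M\rangle\le C(\mathcal R+\|b\|^2+\ell^3)$. Lemma 6(b), convexity of the form $G$, and (14) give
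$$\mathcal F_G\ge\tfrac12\mathcal E'-C(\mathcal N+\ell^3).$$
Thus $\mathbb E\mathcal E'\le C_*\ell^3$.

The event $\mathcal E'>\ell^{3.2}$ has probability at most $C_*\ell^{-0.2}$, and $\mathcal F_G>0$ on it. On this event, replace the cell by the empty cell. This lowers $\mathbb E\mathcal F_G$ and changes $\mathbb EK$ by at most $C_*\ell^{2.9}$.

**Step 3: screen.** Now $\mathcal E'\le\ell^{3.2}$. Put $\nu=\langle X\rangle$ and $\mu'=-\eta*\nu$. The density $\mu'$ is supported in $\Sigma=\{y:\operatorname{dist}(y,\partial O)\le\delta\ell\}$.

Let $\psi_y$ be harmonic in $O$ with boundary values $\eta(y-\cdot)$. Then $|\psi_y|\le C_*\ell^{-3}$. Choose $\vartheta\in C_c^\infty(Q^{5.5})$ equal to $1$ on $Q^6$. The interior gradient estimate gives $\|\nabla(\vartheta\psi_y)\|_2\le C_*\ell^{-5/2}$. Hence
$$|\mu'(y)|=\Big|\int(\eta*\mu)\,\vartheta\psi_y\Big|\le C_*\ell^{-5/2}G(\eta*\mu,\eta*\mu)^{1/2}\le C_*\ell^{-0.9}.$$

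The mass $\int\mu'=-\int\mu$ is an integer. Let $\eta_0$ be a translate of $\eta$ centred on $\partial O$. Choose $s\in[0,1)$ so that $n_+=\mu'_+/Z+s\eta_0$ has integer mass. Then $n_-=Zn_+-\mu'\ge0$ also has integer mass.

Use Lemma 3 to add $\int n_+$ nuclei and $\int n_-$ electrons, with laws proportional to $n_+$ and $n_-$. Take the product with $\Gamma$. The supports of the old and new particles are disjoint, and $\mathcal S$ does not increase. At most $C_*\ell^{2.1}$ particles are added. By Sobolev's inequality and (10) for the hard field, their kinetic energy is at most
$$C_*\ell^{-0.9}(\ell^3+\mathcal R+\|b\|^2)\le C_*\ell^{2.3}.$$

In $Q^7$ and outside $Q^3$, the new particles have the mean potential of $-\nu$, by Newton's theorem. So the new cell is sealed.

Finally, $D(\mu,\mu')=-\|\nu\|_D^2$ and $D(\mu',\mu')\le\|\nu\|_D^2$. By (22) and (23), the new Coulomb energy is at most
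$$\langle V_G\rangle+\tfrac12\langle\|X\|_D^2\rangle-\tfrac12\|\nu\|_D^2\le\langle V_G\rangle+C_*\ell .\qquad∎$$

## 5. Cutting a large system into cells

**Proposition 8.** *Take a sequence as in part 2 of the Theorem, with finite $U_j$, and set $\ell=|\Omega_j|^{0.33}$. There are random sealed cells $\xi$ of side $\ell$ such that, as $j\to\infty$,*
$$\frac{\mathbb E\mathcal F(\xi)}{\ell^3}\le\frac{F_j}{|\Omega_j|}+C(\kappa+\sqrt\delta)+o(1),\qquad\Big|\frac{\mathbb EK(\xi)}{\ell^3}-\rho\Big|\le48\delta\rho+o(1),$$
*where $F_j=F(K_j,\Omega_j,U_j,T)$.*

*Proof.* Drop the index $j$. For large $j$ we have $N+K\le\frac12\ell^{3.1}$. The $2\ell$-neighbourhood $\Omega^+$ of $\Omega$ has diameter less than $U$, and $|\Omega^+|=(1+o(1))|\Omega|$. Let $\Gamma$ be within $1$ of the infimum (7), so that (15) holds.

**Step 1: measure the soft field.** Let $q_s$ be the outcome, $B=\operatorname{curl}q_s$, and $\Gamma^{q_s}$ the conditional state. The soft potential is now classical, with curl $\varphi_s(p)B$. The means of $\mathcal T$, $V$ and $\mathcal M$ are unchanged.

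Let $\mathcal R_s$ be the quantity $\mathcal R$ for the soft marginal. By (9),
$$\mathcal R_s+\mathbb E\mathcal S(\Gamma^{q_s})\le\mathcal S(\Gamma),\qquad\mathcal R_s+\mathbb E\mathcal R(\Gamma^{q_s})\le\mathcal R(\Gamma)\le C|\Omega| .$$
By (4), $\langle|B(x)|^2\rangle_\gamma\le C\kappa^3$. Applying Lemma 1 to $\mathcal W=\frac{1-\kappa}2\int_{\Omega^+}|B|^2$ therefore gives
$$\mathbb E\,\tfrac12\int_{\Omega^+}|B|^2\le\mathcal R_s+C\kappa|\Omega|. \tag{24}$$
By (10), we also have $\mathbb E\|B\|_{L^2(Q)}^2\le C|\Omega|$ for every cube $Q\subset\mathbb R^3$ of side $\ell$.

**Step 2: localize the particles.** Shift the grid by an independent uniform vector in $[0,\ell)^3$. Let $Q_c$, $c\in\mathcal C$, be the cubes that meet $\Omega$. They lie in $\Omega^+$. Let $\theta_c$ be the corresponding translates of $\theta$, and put $\theta_0=(1-\sum\theta_c^2)^{1/2}$.

Apply the isometry $\psi\mapsto(\theta_c\psi)_{c\in\mathcal C\cup\{0\}}$ to every particle, as in [4]. Then remove the coherences between different particle numbers in the pieces. The entropy does not decrease. Each number sector is an ordinary tensor product over the pieces. By the IMS formula, the kinetic energy rises by at most $C_*\ell^{-2}(N+K)$.

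After averaging over the shift, each particle belongs to piece $0$ with probability at most $48\delta$. Trace out this piece. By strong subadditivity, the entropy falls by at most $S(\text{piece }0,\text{hard field})-S(\text{hard field})$.

Apply (13) with $T\lambda\le1$ and $s=\log(1/\delta)$. It shows that $\mathcal S$ rises by at most
$$\mathcal T_0+C\log(1/\delta)\langle\mathcal N_0\rangle+C\delta\langle\mathcal M\rangle .$$
Here $\mathcal T_0$ and $\mathcal N_0$ are the kinetic energy and the particle number that were discarded. So the mean of $\mathcal T+\mathcal S$ rises in this step by at most $(C\sqrt\delta+o(1))|\Omega|$.

Let $V_G^c$ be the conductor interaction of the particles in piece $c$. Averaging over the shift produces the kernel $W$. By Lemma 6(a) and (15),
$$\mathbb E\sum_c\langle V_G^c\rangle=\langle V_W\rangle_\Gamma\le\langle V\rangle_\Gamma+C\sqrt\delta\,|\Omega|. \tag{25}$$

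**Step 3: localize the hard field.** Apply Proposition 5. Step 2 did not change the field marginal, so by (17) the mean cost is $o(|\Omega|)$.

Next pass to the marginals of the individual cubes. The kinetic energy is additive. By subadditivity of entropy, the sum of the quantities $\mathcal S$ of the cubes is at most the joint $\mathcal S$.

In each cube, measure the numbers of electrons and nuclei. By (8), this costs at most $C\log\ell$ per cube.

Finally, put $b_c=B|_{Q_c}$, change gauge in each cube, and replace the classical potential by $a_{b_c}$. By (21) and the last bound of Step 1, the mean kinetic energy changes by $o(|\Omega|)$.

We have produced random inner cells $\xi_c$. Adding the estimates, including (24) and (25), gives
$$\mathbb E\sum_c\mathcal F_G(\xi_c)\le F+\big(C(\kappa+\sqrt\delta)+o(1)\big)|\Omega|,\qquad(1-48\delta)K\le\mathbb E\sum_cK(\xi_c)\le K .$$
Add empty cells to bring their number to $\lfloor|\Omega^+|/\ell^3\rfloor=(1+o(1))|\Omega|/\ell^3$. Choose one cell uniformly at random, translate it to the reference cube, and apply Proposition 7. ∎

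## 6. Assembling a large system from cells

**Proposition 9.** *Fix a large $\ell$ and put $t=1-50\delta$. Suppose a random sealed cell of side $\ell$ satisfies*
$$\mathbb E\mathcal F(\xi)\le\bar f\ell^3,\qquad\big|\ell^{-3}\mathbb EK(\xi)-\rho\big|\le(1-t)\rho .$$
*Then every sequence as in part 2 of the Theorem, with finite $U_j$, satisfies*
$$\limsup_{j\to\infty}F_j/|\Omega_j|\le t\bar f+C(\kappa+\delta)+C_*\ell^{-0.15}.$$

*Proof.* By Carathéodory's theorem, applied to the pair $(K,\mathcal F)$, we may assume that $\xi$ takes three values $\xi_i=(b_i,\Gamma_i)$ with probabilities $p_i$.

**Step 1: arrange the cells.** Group the cubes of the grid into cubic blocks of side $\ell\lfloor|\Omega_j|^{1/6}\rfloor$. The number of blocks inside $\Omega_j$ tends to infinity, and they fill a fraction $1-o(1)$ of $\Omega_j$. Assign type $i$ to a fraction $tp_i+o(1)$ of these blocks, and reserve the rest.

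In a block of type $i$, leave the outermost layer of cubes unoccupied. Fill the other cubes with the images of $\xi_i$ under the reflections of the grid.

The model is invariant under reflections, with vector potentials transforming as vectors, and spins and magnetic fields as pseudovectors. So the reflected cells are sealed and have the same $\mathcal F$ and $\mathcal E$. Their classical fields are the restrictions of the single field $\tilde b_i$.

Put $\rho'=\ell^{-3}\mathbb EK(\xi)$. The number of nuclei still to be placed is $(\rho-t\rho'+o(1))|\Omega_j|$, and $0<\rho-t\rho'\le2(1-t)\rho$. Distribute them evenly among the cubes of the reserved blocks, with $Z$ electrons for each nucleus. Each such cube receives at most $3\rho\ell^3$ nuclei.

In these cubes, use Lemma 3 with uniform laws on $\overline{Q^4}$, with $b=0$ and with the hard field in $\gamma$. This gives sealed cells with $\mathcal F\le C\ell^3$. The particle numbers are now exactly $K_j$ and $ZK_j$, and
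$$\sum_c\mathcal F(\xi_c)\le(t\bar f+C\delta+o(1))|\Omega_j|. \tag{26}$$

Take the product of all the cell states. The cells are sealed, so the mean Coulomb interaction between different cubes is exactly zero.

**Step 2: construct the soft field.** The field $\tilde b_i$ is periodic and divergence-free, with mean zero. So it has the periodic potential $\tilde a_i=\operatorname{curl}(-\Delta)^{-1}\tilde b_i$, whose $L^2$ norm on each cube is at most $C\ell\|b_i\|$.

In each block of type $i$, multiply $\tilde a_i$ by a smooth cutoff supported in the block. Take the cutoff equal to $1$ on the occupied cubes, with gradient at most $C/\ell$. Let $b'$ be the curl of the sum of these potentials, regarded as a field on $\mathbb T_{U_j}$.

On every occupied cube, $b'$ equals the field $b_c$ of the cell there. On every cube, its $L^2$ norm is at most $C\ell^{1.65}$. The outer layers of the blocks have total volume $o(|\Omega_j|)$ and $\ell$ is fixed, so
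$$\|b'\|_2^2\le\sum_c\|b_c\|^2+o(|\Omega_j|).$$

Let $q_0$ be the transverse soft field whose curl is the projection of $b'$ onto the soft modes. Put the soft field in its Gibbs state translated by $q_0$. This adds $\frac12\|\omega q_0\|^2\le\frac12\|b'\|_2^2$ to $\mathcal S$. Up to $o(|\Omega_j|)$, that cost is already included in (26).

The soft potential is now a classical potential with curl $\varphi_s(p)b'$, plus independent centred noise. By (4), the noise has variance at most $C\kappa$, so it costs at most $C\kappa|\Omega_j|$. By (21), after a gauge transformation in each cube, replacing $a_{b_c}$ by this classical potential costs $O(\ell^{-\infty})$ per cube.

**Step 3: join the hard fields.** Apply Proposition 5 from the local system to the global system. Each cell has $\mathcal T+\mathcal R\le\ell^{3.3}$, so by (17) the cost is at most $C_*\ell^{2.85}$ per cube.

Particles in different cubes have disjoint supports. Symmetrizing or antisymmetrizing therefore changes neither the energy nor the entropy. We obtain an admissible state in (7), and (26) gives the claim. ∎

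## 7. Proof of the Theorem

### Part 2 for smooth $\varphi$ and finite $U_j$

Take two sequences with the same limiting density $\rho$. Let $\underline f$ be the lower limit of $F/|\Omega|$ along the first, and $\overline f$ the upper limit along the second. Both are finite by (15).

Apply Proposition 8 along a subsequence that realizes $\underline f$. This gives random sealed cells with arbitrarily large $\ell$. Use each of them in Proposition 9 for the second sequence. Letting $\ell\to\infty$ yields
$$\overline f\le\underline f+C(\kappa+\sqrt\delta).$$
Since $C$ does not depend on $\kappa$ or $\delta$, we get $\overline f\le\underline f$. So the limit exists and does not depend on the sequence.

For convexity, apply Proposition 8 to two densities in the same domains, so that $\ell$ is the same for both. Mix the two random cells with weights $\lambda$ and $1-\lambda$, and apply Proposition 9. This gives
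$$f(\lambda\rho_1+(1-\lambda)\rho_2,T)\le\lambda f(\rho_1,T)+(1-\lambda)f(\rho_2,T).$$

### Part 2 for non-increasing $\varphi$ and finite $U_j$

For $1<s<2$, choose a smooth probability density $\zeta$ supported in $[1,s]$. Put
$$\varphi^-(k)=\int\varphi(rk)\zeta(r)\,dr,\qquad\varphi^+(k)=\varphi^-(k/s).$$
These form factors are smooth, satisfy $\varphi^-\le\varphi\le\varphi^+$, and agree on a fixed neighbourhood of $0$. Let $f^\pm$ be their thermodynamic limits.

By dominated convergence, $\int((\varphi^+)^2-(\varphi^-)^2)|k|^{-2}dk\to0$ as $s\downarrow1$. So (5) gives, with $o(1)$ referring to $s\downarrow1$,
$$f^+(\rho,T)-o(1)\le\liminf_j\frac{F_j}{|\Omega_j|}\le\limsup_j\frac{F_j}{|\Omega_j|}\le f^-(\rho,T)+o(1). \tag{27}$$

Under the dilation $x\mapsto sx$, the Hamiltonian for $(\varphi^+,\Omega,U)$ becomes $s(s\tau+\alpha V+H_f)$ for $(\varphi^-,s\Omega,sU)$. Since $\tau\ge0$,
$$f^+(\rho,T)\ge s^4f^-(\rho/s^3,T/s). \tag{28}$$

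By (15), the functions $f^-$ are locally bounded, uniformly in $s$. They are convex in $\rho$. Moreover, $f^--c_0T^4$ is concave in $T>0$, for a universal constant $c_0$. To see this, compute $f^-$ with cubes of side $L$ and $U=4L$. The unsubtracted free energy is concave in $T$, and the Planck free energy divided by $L^3$ tends to $-c_0T^4$.

Hence the $f^-$ are locally Lipschitz in $\rho>0$ and in $T>0$, uniformly in $s$. At $T=0$ only the statement about $\rho$ is needed. Now (28) gives $f^+(\rho,T)\ge f^-(\rho,T)-o(1)$.

By (27), the limit of $F_j/|\Omega_j|$ exists and equals $\lim_{s\downarrow1}f^-(\rho,T)$. It is independent of the sequence and convex in $\rho$.

### Part 1

Fix $K$ and $\Omega$, and allow constants to depend on them. The product of a fixed matter state with $\gamma$ shows $F\le C$. By (11) and (14), near-minimizers satisfy $\mathcal T+\mathcal R\le C$, uniformly for large $U$.

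Given $\epsilon>0$, write $\varphi^2=\varphi_1^2+\varphi_2^2$, where $\varphi_1$ is smooth and vanishes near $0$, and where $U^{-3}\sum\varphi_2^2|k|^{-2}\le\epsilon$ for large $U$. We can take $\varphi_1=\chi_h\varphi$ or $\varphi_1=\chi_h\varphi^-$. By (5), $F_\varphi\le F_{\varphi_1}+C\epsilon$.

For the converse bound, let $A_2$ be the potential of the second field. The Schwarz inequality gives $|\partial^\beta A_2(x)|^2\le C\epsilon\|\omega q_2\|^2$ for $|\beta|\le2$. The corresponding thermal variances are at most $C\epsilon$. By Sobolev's inequality and (10), a near-minimizer satisfies $\langle\sup_\Omega|A_2|^2\rangle\le C\epsilon$.

Trace out the second field. This does not increase $\mathcal S$, and it changes $\mathcal T^{1/2}$ by at most $C\sqrt\epsilon$. Hence $|F_\varphi-F_{\varphi_1}|\le C\sqrt\epsilon$ for all large $U$.

Now apply (16) to the field with form factor $\varphi_1$, in both directions. Use a single cube with $\Omega\subset Q^3$, and $\bar n=N+K$. This gives
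$$|F_{\varphi_1}(K,\Omega,U,T)-F_{\varphi_1}(K,\Omega,\ell,T)|\le C_*\ell^{-1/2}\qquad(U\ge2\ell).$$
So $F_{\varphi_1}$ converges as $U\to\infty$. Since $\epsilon$ is arbitrary, so does $F_\varphi$.

Finally, part 1 lets us replace each $U_j=\infty$ in part 2 by a finite value, changing $F_j$ by at most $1$. This completes the proof. ∎
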